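\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\sK}{\mathsf K}
\newcommand{\sm}{\mathsf m}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\ba}{\mathbf a}
\newcommand{\dd}{\mathbf d_1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ov}{\overline}

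\begin{document}
\title[Mean field games without monotonicity]{Uniqueness and convergence rates for mean field games without monotonicity under a spatially correlated common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study second-order mean field games on the torus, in any dimension, whose common noise is a Brownian vector field that transports the players. The field may be arbitrarily small. We prove that it restores uniqueness. With no monotonicity, separability or short-time assumption, the game has exactly one equilibrium in law, even if the data are only measurable functions of the population. For Lipschitz data, all closed-loop Nash equilibria of the $N$-player game converge to this equilibrium at the rate of the empirical measure, and for smooth data their values converge at the rate $1/N$. The same noise gives the rate $1/N$ in non-convex optimal control of McKean--Vlasov dynamics. The main point of the proof is that optimal feedbacks belong to the Cameron--Martin space of the noise.
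\end{abstract}

\maketitle

\section{Introduction}

We consider a differential game between $N$ players on the torus $\T^d$, $d\ge1$. The state of player $i$ evolves according to
\begin{equation}\label{dyn}
dX^i_t=\alpha^i_t\,dt+\sqrt2\,dB^i_t+\sigma(X^i_t)\,dW_t,\qquad X^i_{t_0}=x^i .
\end{equation}
This player observes all the states and chooses $\alpha^i$ in order to minimize
\begin{equation}\label{cost}
J^i(\alpha)=\E\Big[\int_{t_0}^T L(X^i_t,\alpha^i_t,m^{N,i}_{\bX_t})\,dt+G(X^i_T,m^{N,i}_{\bX_T})\Big],
\end{equation}
where $m^{N,i}_{\bx}$ is the empirical measure of the other players. The $B^i$ are independent idiosyncratic noises. The common noise is the Brownian vector field $\sigma(x)W_t=\sum_k\sigma_k(x)W^k_t$, with spatial covariance $q(x-y)I_d$.

The usual common noise, which shifts all players by the same amount, corresponds to a constant $q$. We assume instead that the Fourier coefficients of $q$ are positive and decay like a power. The part of the noise which is not a rigid shift may be as small as we like, and may have any prescribed finite number of derivatives.

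With $H(x,p,m)=\sup_a\{-a\cdot p-L(x,a,m)\}$, Markovian equilibria are described by the Nash system
\begin{equation}\label{nash}
\begin{aligned}
-\partial_tv^{N,i}-\cL^Nv^{N,i}&+H(x^i,D_{x^i}v^{N,i},m^{N,i}_\bx)\\
&+\sum_{j\ne i}D_pH(x^j,D_{x^j}v^{N,j},m^{N,j}_\bx)\cdot D_{x^j}v^{N,i}=0,
\end{aligned}
\end{equation}
with $v^{N,i}(T,\bx)=G(x^i,m^{N,i}_\bx)$ and
\[
\cL^N=\sum_{i=1}^N\Delta_{x^i}+\frac12\sum_{i,j=1}^Nq(x^i-x^j)\tr D^2_{x^ix^j}.
\]

\subsection{Our results}
Cardaliaguet, Daudin, Jackson and Souganidis \cite{CDJS} obtained an algebraic convergence rate in mean field control without convexity. They pointed out that the corresponding question for games is open. There are two obstacles: the limit game may have many equilibria, and estimates for \eqref{nash} which are uniform in $N$ are lacking. We show that the noise in \eqref{dyn} removes both, in every dimension and for every horizon.

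First, the mean field game has a unique equilibrium in law for each initial condition (Theorem \ref{thm.unique}). The dependence of $H$ and $G$ on the measure may be merely bounded and measurable. We denote by $U(t,x,m)$ the value of this equilibrium.

Second, if the data are Lipschitz in the measure, then every closed-loop Nash equilibrium $\alpha$ satisfies, for all $i$ and all initial positions,
\begin{equation}\label{rate}
|J^i(\alpha)-U(t_0,x^i,m^{N,i}_\bx)|\le Cr_N,\qquad
r_N=\begin{cases}N^{-1/2}&d=1,\\ N^{-1/2}\sqrt{\log(1+N)}&d=2,\\ N^{-1/d}&d\ge3.\end{cases}
\end{equation}
The trajectories converge at the same rate. For smooth data, \eqref{rate} holds with $1/N$ in place of $r_N$ (Theorem \ref{thm.nash}). These are the usual rates for particles which are not controlled at all.

Third, for the control problem of \cite{CDJS}, posed on the torus and driven by this noise, the value functions converge at the rate $1/N$, globally and without convexity (Theorem \ref{thm.control}).

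\subsection{Background and related literature}
Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} proved the convergence of the Nash system by means of a smooth solution of the master equation, which they constructed under the monotonicity condition of Lasry and Lions \cite{LL}. Displacement monotonicity provides another sufficient condition; see \cite{GMMZ,JM}. Without a structural condition, Lacker \cite{La} and Lacker and Le Flem \cite{LLF} showed by compactness that limit points of closed-loop equilibria are weak mean field equilibria. This gives neither a single limit nor a rate. Selection results are available for special models, see for instance \cite{CD}.

The idea that a common noise may restore uniqueness has been carried out in several settings. Foguen Tchuendom \cite{FT} treated linear-quadratic games, which reduce to a finite-dimensional system. Bayraktar, Cecchin, Cohen and Delarue \cite{BCCD1,BCCD2} treated finite state spaces with a Wright--Fisher noise, including the convergence of suitably weighted $N$-player games. Delarue \cite{De} forced a Hilbertian lift of the game by an infinite-dimensional Ornstein--Uhlenbeck process. Delarue and Ouknine \cite{DO} treated games in dimension one by means of the rearranged stochastic heat equation. We are not aware of an earlier result of this kind for general Hamiltonians in $d\ge2$, or of a convergence rate for the Nash system of a general non-monotone game in continuous space on an arbitrary horizon.

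Particles moving in a random field as in \eqref{dyn} were studied by Coghi and Flandoli \cite{CF}. The idea of absorbing a drift into such a field with Girsanov's theorem is not ours. Marx \cite{Ma} used it for McKean--Vlasov equations in dimension one, and Galeati and Luo \cite{GL} for equations of fluid mechanics. In those works the drift is a prescribed function of the solution. In a game it is produced by a backward equation which is driven by the same noise.

For control problems, the rate of \cite{CDJS} was improved to $N^{-1/2}$ for smooth data by Daudin, Delarue and Jackson \cite{DDJ}. Munoz \cite{Mu} found the optimal rate for Lipschitz data. The rate $1/N$ holds locally in a region of strong regularity \cite{CJMS}. Without common noise it cannot hold globally in general, as follows from Chaintron and Daudin \cite{ChD}.

\subsection{More about our results}
The function $U$ is the natural solution of the master equation. The term of that equation which creates shocks is
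\[
\int_{\T^d}D_mU(t,x,m,y)\cdot D_pH\big(y,D_xU(t,y,m),m\big)\,m(dy).
\]
It is the derivative of $U$ when $m$ is transported by the optimal feedback. Our noise diffuses $m$ along every sufficiently smooth vector field, and so acts as a viscosity in the direction where it is needed. We prove that $U$ is Lipschitz in $m$ on any horizon. We neither need nor claim that it is a classical solution.

The results do not cover a constant $q$. In that case, if the data are invariant under translations, the noise disappears in a moving frame, so it cannot be expected to restore uniqueness. Accordingly, our constants depend on the lower bound on the Fourier coefficients of $q$, and we say nothing about the limit of vanishing noise.

\subsection{Strategy of the proof}
The Cameron--Martin space of the noise is a Sobolev space $H^s$. Suppose that the optimal feedback $-D_pH(\cdot,Du_t,m_t)$ is bounded in $H^s$. A change of probability then removes it from the dynamics of the population, and the forward-backward system of the game becomes a single backward equation.

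The difficulty is that the representative player is also transported by the noise, whose sample paths have only $s-d/2$ derivatives. A pathwise argument seems to lose these $d/2$ derivatives, and taking $s$ larger does not help. We avoid the loss with an $L^2$ estimate for the backward equation which holds at the level $u\in H^{s+1}$ (Lemma \ref{lem.key}). After the change of probability, the equation contains a new quadratic term. It is linear in the martingale integrand, and this is enough for a contraction argument on any horizon.

To study the Nash system, we solve the same backward equation with the population replaced by finitely many uncontrolled particles. The solution depends on each particle only to order $1/N$. It therefore solves \eqref{nash} up to an error $1/N$, and can play the role that the solution of the master equation has in \cite{CDLL}. No second derivative in the measure is required.

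\subsection{Organization of the paper}
Section \ref{sec.main} contains the assumptions and the statements. The backward equation is studied in Section \ref{sec.back}. The three theorems are proved in Sections \ref{sec.unique}, \ref{sec.nash} and \ref{sec.control}. Some standard tools are collected in the Appendix.

\subsection{Notation}
The set $\cP$ of probability measures on $\T^d=\R^d/\Z^d$ carries the $1$-Wasserstein distance $\dd$. We write
\[
m^N_\bx=\frac1N\sum_j\delta_{x^j},\qquad m^{N,i}_\bx=\frac1{N-1}\sum_{j\ne i}\delta_{x^j},
\]
and $\bx^{-i}$ is $\bx$ with $x^i$ removed. Filtrations satisfy the usual conditions, $\E_t$ is the conditional expectation at time $t$, and $\mathcal E$ is the stochastic exponential. We set $\nu=1+q(0)/2$. The constants $c,C>0$ depend on $d$, $T$ and the constants in the assumptions. They never depend on the number of particles, the initial condition or the probability space.

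\section{Assumptions and main results}\label{sec.main}

\subsection{Assumptions}
We fix an integer $s\ge d+2$ and a constant $C_0$. The function $q:\T^d\to\R$ is even and
\begin{equation}\label{hyp.q}
C_0^{-1}(1+|l|)^{-2s}\le\hat q(l)\le C_0(1+|l|)^{-2s}\qquad\text{for all }l\in\Z^d.
\end{equation}
In particular $q\in C^{s+1}$. Let $\mathsf D(m)=(H(\cdot,\cdot,m),G(\cdot,m))$ and
$\mathcal X_R=C^{s+3}(\T^d\times\ov B_R)\times C^{s+3}(\T^d)$. We assume that
\begin{equation}\label{hyp.H}
\begin{cases}
\mathsf D:\cP\to\mathcal X_R\text{ is bounded and Borel for every }R,\\
C_0^{-1}I_d\le D^2_{pp}H\le C_0I_d\quad\text{and}\quad|D_xH(x,p,m)|\le C_0(1+|p|).
\end{cases}
\end{equation}
The Lagrangian is $L(x,a,m)=\sup_p\{-a\cdot p-H(x,p,m)\}$. Conditions \eqref{hyp.q} and \eqref{hyp.H} are in force throughout. For the convergence results we also assume that
\begin{equation}\label{hyp.lip}
\mathsf D:(\cP,\dd)\to\mathcal X_R\text{ is Lipschitz for every }R.
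\end{equation}
For the rate $1/N$ in the game we further assume that, for some $\varrho>d/2$ and every $R$ and $m$, there is a linear map $\mathsf D'(m):H^{-\varrho}\to\mathcal X_R$, of norm at most $C_R$, such that
\begin{equation}\label{hyp.smooth}
\|\mathsf D(m')-\mathsf D(m)-\mathsf D'(m)(m'-m)\|_{\mathcal X_R}\le C_R\|m'-m\|^2_{H^{-\varrho}}\quad\text{for all }m'\in\cP.
\end{equation}

\begin{rmk}
(i) All the conditions hold for
\[
H=\tfrac12|p|^2+\mathsf v(x,\phi*m(x))\cdot p-\mathsf f(x,\phi*m(x)),\qquad G=\mathsf g(x,\phi*m(x)),
\]
with arbitrary smooth $\mathsf v,\mathsf f,\mathsf g,\phi$.

(ii) If $q$ satisfies \eqref{hyp.q}, so does $2a_0+\epsilon q$ for any $a_0\ge0$ and $\epsilon>0$, with another $C_0$. Thus our noise may be an arbitrarily small perturbation of the common noise of \cite{CDJS}.
\end{rmk}

\subsection{The formulation of the problems}

\subsubsection{The noise}
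Let $\sK$ be the space $H^s(\T^d;\R^d)$ with the norm $\|\beta\|_\sK^2=\sum_l|\hat\beta(l)|^2/\hat q(l)$, and let $(\sigma_k)_{k\ge1}$ be its real trigonometric orthonormal basis. We identify $\beta\in\sK$ with its coordinates $(\beta^k)\in\ell^2$, so that $\beta(x)=\sum_k\beta^k\sigma_k(x)$. For any partial derivative $\partial$,
\begin{equation}\label{cov}
\sum_k\sigma_k(x)\otimes\sigma_k(y)=q(x-y)I_d,\qquad\sum_k\partial\sigma_k\otimes\sigma_k=0,\qquad\sum_k|D\sigma_k|^2\le C.
\end{equation}
The process $W=(W^k)_{k\ge1}$ is a sequence of independent real Brownian motions.

\subsubsection{The mean field game}
Fix $(t_0,m_0)\in[0,T]\times\cP$. An \emph{environment} is a filtered probability space $(\Omega^0,\mathbb F^0,\bP^0)$ carrying $W$ and a continuous adapted $\cP$-valued process $m$ with $m_{t_0}=m_0$. We take its product with the canonical space of a Brownian motion $B$ and of an independent initial state $X_{t_0}$ with law $m_0$. A control is a square-integrable progressively measurable process $a$ on this product. Its state and its cost are
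\[
dX_t=a_t\,dt+\sqrt2\,dB_t+\sigma(X_t)\,dW_t,\qquad
J(a)=\E\Big[\int_{t_0}^TL(X_t,a_t,m_t)\,dt+G(X_T,m_T)\Big].
\]
An \emph{equilibrium} is an environment together with an optimal control such that, for every $t$, $m_t$ is the conditional law of $X_t$ given $\Omega^0$. We do not require $m$ to be adapted to $W$. Equilibria are therefore weak, in the spirit of \cite{CDL}.

\subsubsection{The $N$-player game}
Fix $(t_0,\bx)$. On the canonical space of $(W,B^1,\dots,B^N)$, let $\bX$ solve \eqref{dyn} with $\alpha=0$. The filtration is then also the one generated by $(\bX,W)$. A \emph{closed-loop strategy} is a bounded progressively measurable process with values in $\R^d$; the bound is arbitrary. A profile $\alpha=(\alpha^1,\dots,\alpha^N)$ defines the probability $\bP^\alpha$ with density $\mathcal E(\sum_i\int\alpha^i\cdot dB^i/\sqrt2)_T$. Under $\bP^\alpha$, the process $\bX$ solves \eqref{dyn} with the Brownian motions $B^{i,\alpha}=B^i-\int\alpha^i\,dt/\sqrt2$. The cost \eqref{cost} is computed under $\bP^\alpha$.

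The profile is a \emph{Nash equilibrium} if $J^i(\alpha)\le J^i(\beta^i,\alpha^{-i})$ for all $i$ and all strategies $\beta^i$. By verification, a classical solution of \eqref{nash} with bounded gradient gives a Nash equilibrium with $J^i=v^{N,i}(t_0,\bx)$. For the solvability of such systems at fixed $N$ we refer to \cite{BF}.

\subsubsection{The control problem}
Here the data are a Hamiltonian $H_0(x,p)$, with Lagrangian $L_0$, and two maps $\cF,\cG:\cP\to\R$ with continuous linear derivatives. For the dynamics \eqref{dyn} we set
\[
\cV^N(t_0,\bx)=\inf_\alpha\E\Big[\int_{t_0}^T\Big(\frac1N\sum_iL_0(X^i_t,\alpha^i_t)+\cF(m^N_{\bX_t})\Big)dt+\cG(m^N_{\bX_T})\Big],
\]
where the infimum is over square-integrable controls on arbitrary filtered spaces. Similarly,
\[
\cU(t_0,m_0)=\inf\E\Big[\int_{t_0}^T\big(L_0(X_t,a_t)+\cF(m_t)\big)dt+\cG(m_T)\Big].
\]
This infimum is over the spaces $\Omega^0$ and the controls $a$ described above, with $m_t$ now defined as the conditional law of $X_t$ given $\Omega^0$.

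\subsection{The main results}

\begin{thm}\label{thm.unique}
For every $(t_0,m_0)$ the mean field game has an equilibrium, and the law of $(W,m,X)$ is the same for all equilibria. In any equilibrium, the optimal cost of a player who starts from $x$ is a deterministic number $U(t_0,x,m_0)$, and $\|U(t_0,\cdot,m_0)\|_{H^{s+1}}\le C$.

If \eqref{hyp.lip} holds, then $U$ is continuous and
\[
\|U(t,\cdot,m)-U(t,\cdot,m')\|_{H^{s+1}}\le C\dd(m,m').
\]
In this case $m$ is adapted to $W$, and the optimal control is $\ba(t,X_t,m_t)$, where
\[
\ba(t,x,m)=-D_pH(x,D_xU(t,x,m),m).
\]
\end{thm}

\begin{thm}\label{thm.nash}
Assume \eqref{hyp.lip}. For all $N\ge2$, all $(t_0,\bx)$, every Nash equilibrium $\alpha$ and every $i$,
\[
|J^i(\alpha)-U(t_0,x^i,m^{N,i}_\bx)|\le Cr_N .
\]
If \eqref{hyp.smooth} also holds, the right-hand side can be replaced by $C/N$.

Moreover, let $m$ be the equilibrium which starts from $(t_0,m^N_\bx)$ and is driven by $W$. Let $\tilde X^i$ start from $x^i$ and follow the feedback $\ba(t,\cdot,m_t)$, with the noises $B^{i,\alpha}$ and $W$. Then
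\[
\E^\alpha\Big[\sup_{t_0\le t\le T}|X^i_t-\tilde X^i_t|^2\Big]\le Cr_N^2 .
\]
\end{thm}

\begin{thm}\label{thm.control}
Assume that $H(x,p,m)=H_0(x,p)-\frac{\delta\cF}{\delta m}(m,x)$ and $G(x,m)=\frac{\delta\cG}{\delta m}(m,x)$ satisfy \eqref{hyp.H} and \eqref{hyp.lip}. Then, for all $N$ and $(t,\bx)$,
\[
|\cV^N(t,\bx)-\cU(t,m^N_\bx)|\le C/N .
\]
\end{thm}

\section{The backward equation}\label{sec.back}

In this section we work on an arbitrary filtered probability space carrying $W$. We write the time interval as $[0,T]$; the constants are uniform over shorter intervals.

\subsection{The linear estimates}
For a parameter $\mu\ge1$ we use the Sobolev norms
\[
\|f\|_r^2=\sum_{l\in\Z^d}\rho(l)^{2r}|\hat f(l)|^2,\qquad\rho(l)=(\mu^2+4\pi^2|l|^2)^{1/2}.
\]
For a sequence of functions $v=(v^k)$ and for $\beta\in\sK$ we set
\[
\|v\|_r^2=\sum_k\|v^k\|_r^2,\qquad\cS v=\sum_k\sigma_k\cdot Dv^k,\qquad v\cdot\beta=\sum_kv^k\beta^k .
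\]
Note that $\|v\cdot\beta\|_r\le\|v\|_r\|\beta\|_\sK$.

The following estimate is the key one. It says that $\cS v$ has the regularity of the Cameron--Martin space, and not only that of the sample paths of the noise.

\begin{lem}\label{lem.key}
If $\mu$ is large enough, then $\|\cS v\|_s^2\le(q(0)+\frac12)\|v\|_{s+1}^2$ for all $v$.
\end{lem}

\begin{proof}
We claim that, for $\mu$ large and all $l'\in\Z^d$,
\begin{equation}\label{conv}
\sum_l\hat q(l-l')\rho(l)^{-2s}\le(q(0)+\tfrac12)\rho(l')^{-2s}.
\end{equation}
Let $\epsilon\in(0,1)$. If $2\pi|l-l'|\le\epsilon\rho(l')$, then $\rho(l)\ge(1-\epsilon)\rho(l')$. These terms contribute at most $(1-\epsilon)^{-2s}q(0)\rho(l')^{-2s}$. For the other terms, \eqref{hyp.q} gives $\hat q(l-l')\le C\epsilon^{-2s}\rho(l')^{-2s}$, with $C$ independent of $\mu$. They contribute at most $C\epsilon^{-2s}\rho(l')^{-2s}\sum_l\rho(l)^{-2s}$. The last sum tends to $0$ as $\mu\to\infty$, because $2s>d$. Taking $\epsilon$ small and then $\mu$ large proves \eqref{conv}.

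For a smooth function $\phi$, the first identity in \eqref{cov} gives
\[
\sum_k\big|\widehat{\dv(\sigma_k\phi)}(l)\big|^2=4\pi^2|l|^2\sum_{l'}\hat q(l-l')|\hat\phi(l')|^2 .
\]
Since $4\pi^2|l|^2\le\rho(l)^2$, it follows from \eqref{conv} that
\[
\sum_k\|\dv(\sigma_k\phi)\|_{-s-1}^2\le(q(0)+\tfrac12)\|\phi\|_{-s}^2 .
\]
We conclude by duality, since $\int\phi\,\cS v=-\sum_k\int v^k\dv(\sigma_k\phi)$.
\end{proof}

We fix such a $\mu$. We write $\|\cdot\|$ for $\|\cdot\|_{s+1}$ and $\langle\cdot,\cdot\rangle$ for its scalar product, extended to $H^{s+2}\times H^s$. Set $\eta=1/(2q(0)+2)$. The lemma and Young's inequality give
\[
2|\langle u,\cS v\rangle|\le(q(0)+1)\|u\|_{s+2}^2+(1-\eta)\|v\|^2 .
\]
Since $2\nu=q(0)+2$, we obtain, for every $\theta\in[0,1]$,
\begin{equation}\label{coerc}
2\langle u,\nu\Delta u+\theta\cS v\rangle-\|v\|^2\le-\|u\|_{s+2}^2-\eta\|v\|^2+2\nu\mu^2\|u\|^2 .
\end{equation}

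We study equations of the form
\begin{equation}\label{lin}
-du_t=(\nu\Delta u_t+\cS v_t+g_t)\,dt-v_t\cdot dW_t-dM_t .
\end{equation}
A solution consists of a c\`adl\`ag adapted $H^{s+1}$-valued process $u$, a progressively measurable process $v$, and an $H^{s+1}$-valued local martingale $M$ orthogonal to $W$. We require that
$\int_0^T(\|u\|_{s+2}^2+\|v\|^2+\|g\|_s^2)\,dt<\infty$ almost surely. The solution is \emph{bounded} if $\sup_t\|u_t\|$ is bounded by a constant. The energy method used below is classical for such equations; see \cite{Pe,MY}.

\begin{lem}\label{lem.energy}
Let $(u,v,M)$ solve \eqref{lin}, possibly with $\theta\cS$ in place of $\cS$. Assume that, for nonnegative adapted processes $\lambda$ and $\psi$,
\[
2\langle u,g\rangle\le\|u\|_{s+2}^2+\tfrac\eta2\|v\|^2+\lambda\|u\|^2+\psi .
\]
Set $\Gamma_t=\exp\int_0^t(2\nu\mu^2+\lambda_\tau)\,d\tau$ and assume that $\E[\Gamma_T\sup_t\|u_t\|^2]<\infty$. Then
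\[
\Gamma_t\|u_t\|^2+\frac\eta2\,\E_t\int_t^T\Gamma_\tau\|v_\tau\|^2d\tau\le\E_t\Big[\Gamma_T\|u_T\|^2+\int_t^T\Gamma_\tau\psi_\tau\,d\tau\Big].
\]
\end{lem}

\begin{proof}
By It\^o's formula, $d\|u\|^2$ is the sum of $(\|v\|^2-2\langle u,\nu\Delta u+\theta\cS v+g\rangle)\,dt$, of the nonnegative term $d[M]$, and of the differential of a local martingale. In view of \eqref{coerc}, the process
$\Gamma_t\|u_t\|^2+\int_0^t\Gamma_\tau(\psi_\tau-\frac\eta2\|v_\tau\|^2)\,d\tau$ is a local submartingale. The claim follows by localization.
\end{proof}

We will often use this lemma when $g=g_1+g_2$ with $\|g_1\|_s\le C(\|u\|+f)$ and $\|g_2\|\le C\|v\|$. In that case $\lambda$ is a constant and $\psi=Cf^2$. The next variant allows an unbounded coefficient, in the spirit of \cite{BC}.

\begin{lem}\label{lem.Lp}
Let $V,f\ge0$ be adapted processes with $\E_t\int_t^TV_\tau^2d\tau\le C_1$ for all $t$. Let $(y,z,M)$ be a bounded solution of \eqref{lin} with $g=g_1+g_2$, where
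\[
\|g_1\|_s\le C_1(\|y\|+f),\qquad\|g_2\|\le C_1\|z\|+C_1V(\|y\|+f).
\]
Then, for every $p\ge2$, there is a constant $C_p$, which also depends on $C_1$, such that
\[
\Big\|\sup_t\|y_t\|^2+\int_0^T\|z_t\|^2dt\Big\|_{L^p}\le C_p\Big\|\,\|y_T\|^2+\int_0^Tf_t^2dt\Big\|_{L^{2p}}.
\]
\end{lem}

\begin{proof}
By Young's inequality, Lemma \ref{lem.energy} applies with $\lambda=C_p+V^2/(4pC_1)$ and $\psi=C_pf^2$. Indeed, Lemma \ref{lem.mart}(i) gives $\|\Gamma_T\|_{L^{2p}}\le C_p$. Hence
\[
\|y_t\|^2+\E_t\int_t^T\|z_\tau\|^2d\tau\le C_p\,\E_t\zeta,\qquad\zeta=\Gamma_T\Big(\|y_T\|^2+\int_0^Tf_t^2dt\Big).
\]
We conclude with Doob's inequality, Lemma \ref{lem.mart}(ii) and H\"older's inequality.
\end{proof}

\subsection{The Hamilton--Jacobi equation}
We call \emph{admissible data} a progressively measurable Hamiltonian $H_t(x,p)$ and a random terminal condition $\xi(x)$ which satisfy the bounds in \eqref{hyp.H}, with the same constants. We set
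\[
b_t(u)=-D_pH_t(\cdot,Du).
\]
Since $s>d/2$, the space $H^s$ is an algebra. We use the standard Moser estimate \cite[Chapter 13]{Ta},
\begin{equation}\label{moser}
\|H_t(\cdot,Du)\|_s+\|b_t(u)\|_\sK\le C(\|Du\|_\infty)\,(1+\|u\|).
\end{equation}
By Taylor's formula, the maps $u\mapsto H_t(\cdot,Du)\in H^s$ and $u\mapsto b_t(u)\in\sK$ are of class $C^{1,1}$ on bounded subsets of $H^{s+1}$.

\begin{prop}\label{prop.hj}
For admissible data, the equation
\begin{equation}\label{hj}
-du=\big(\nu\Delta u+\cS v-H_t(x,Du)\big)dt-v\cdot dW-dM,\qquad u_T=\xi,
\end{equation}
has a unique bounded solution, and $\|u_t\|\le C$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{lem.energy} applied to the difference of two solutions.

\emph{Step 1: a truncated equation.} Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$, the map $\mathcal H_t(u)=\chi(\|u\|/R)H_t(\cdot,Du)$ is bounded and globally Lipschitz from $H^{s+1}$ to $H^s$. For $\theta\in[0,1]$ and an adapted $f\in L^2(\Omega\times[0,T];H^s)$, consider
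\[
-du=\big(\nu\Delta u+\theta(\cS v-\mathcal H_t(u))+f\big)dt-v\cdot dW-dM,\qquad u_T=\xi,
\]
in the class of square-integrable solutions. For $\theta=0$ it is solved by
\[
u_t=\E_t\Big[e^{\nu(T-t)\Delta}\xi+\int_t^Te^{\nu(\tau-t)\Delta}f_\tau\,d\tau\Big]
\]
and the Kunita--Watanabe decomposition. By Lemma \ref{lem.energy}, whenever the equation is solvable for all $f$, the map $f\mapsto(u,v)$ is Lipschitz for the norm $(\E\int(\|u\|^2+\|v\|^2))^{1/2}$, uniformly in $\theta$. The map $(u,v)\mapsto\cS v-\mathcal H(u)$ is Lipschitz in the opposite direction. The contraction principle therefore extends solvability from $\theta$ to $\theta+\theta_0$, with $\theta_0>0$ fixed. We obtain a solution for $\theta=1$ and $f=0$. By Lemma \ref{lem.energy} it is bounded, by a constant which for the moment depends on $R$.

\emph{Step 2: the gradient bound.} Put $\chi_t=\chi(\|u_t\|/R)$. On an extension of the space, let $X$ start from $(t_1,x)$ and solve
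\[
dX_t=\chi_tb_t(u_t)(X_t)\,dt+\sqrt2\,dB_t+\sigma(X_t)\,dW_t .
\]
The drift is bounded and Lipschitz in space. We apply Lemma \ref{lem.iw} to the partial derivatives of $u$. The process $P_t=Du_t(X_t)$ satisfies
\begin{equation}\label{adj}
-dP_t=\Big(\sum_kD\sigma_k(X_t)^\top Z^k_t-\chi_tD_xH_t(X_t,P_t)\Big)dt-d\mathcal N_t .
\end{equation}
Here $\mathcal N$ is a local martingale with $d[\mathcal N,W^k]=Z^kdt$, and $Z^k=(Dv^k+D^2u\,\sigma_k)(X)$. We used the second identity in \eqref{cov} to replace $Dv^k$ by $Z^k$ in the drift. This drift is bounded by $C(1+|P|+|Z|)$, and $|P_T|\le C$. It\^o's formula for $e^{Ct}(1+|P_t|^2)$ gives $|Du_{t_1}(x)|\le C$, with $C$ independent of $R$.

\emph{Step 3: removing the truncation.} By Step 2 and \eqref{moser}, $\|\mathcal H_t(u_t)\|_s\le C(1+\|u_t\|)$ with $C$ independent of $R$. Lemma \ref{lem.energy} gives $\|u_t\|\le C$, again independently of $R$. For $R$ large we have $\chi_t\equiv1$.
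\end{proof}

Let $R_0$ be the bound on $|Du|$ given by the proposition. We denote by $|\cdot|_*$ the norm of $C^{s+3}(\T^d\times\ov B_{R_0})$.

\subsection{The decoupled equation}
The game will be reduced to the equation
\begin{equation}\label{dec}
-du=\big(\nu\Delta u+\cS v-H_t(x,Du)+v\cdot b_t(u)\big)dt-v\cdot dW-dM,\qquad u_T=\xi .
\end{equation}

\begin{prop}\label{prop.dec}
For admissible data, \eqref{dec} has a unique bounded solution, and
\begin{equation}\label{bounds}
|Du_t|\le R_0,\qquad\|u_t\|^2+\E_t\int_t^T\|v_\tau\|^2d\tau\le C .
\end{equation}
If $(u',v')$ corresponds to admissible data $(H',\xi')$, then, for every $p\ge2$,
\begin{equation}\label{stab}
\Big\|\sup_t\|u_t-u'_t\|^2+\int_0^T\|v_t-v'_t\|^2dt\Big\|_{L^p}\le C_p\Big\|\,\|\xi-\xi'\|^2+\int_0^T|H_t-H'_t|_*^2dt\Big\|_{L^{2p}}.
\end{equation}
\end{prop}

\begin{proof}
Let $\beta$ be a bounded progressively measurable $\sK$-valued process. Under the probability with density $\mathcal E(\int\beta\cdot dW)_T$, the process $W^\beta=W-\int\beta\,dt$ is a Brownian motion, and the local martingales orthogonal to $W$ are unchanged. Equation \eqref{dec}, with $v\cdot\beta$ in place of $v\cdot b_t(u)$, is exactly \eqref{hj} driven by $W^\beta$. By Proposition \ref{prop.hj} it has a unique bounded solution $(u^\beta,v^\beta,M^\beta)$, and the bounds on $u^\beta$ \emph{do not depend on} $\beta$. Hence $\|b_t(u^\beta_t)\|_\sK\le C_2$ for some fixed $C_2$.

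It follows that bounded solutions of \eqref{dec} correspond to fixed points of $\beta\mapsto b(u^\beta)$ in the set $\{\|\beta\|_\sK\le C_2\}$. On this set, Lemma \ref{lem.energy}, applied under the original probability, gives $\E_t\int_t^T\|v^\beta\|^2\le C$.

For $\gamma>0$, let $[\beta]_\gamma$ be the essential supremum of $e^{-\gamma(T-t)}\|\beta_t\|_\sK$. Define $[u]_\gamma$ in the same way with $\|u_t\|$. For $\beta,\beta'$ in the above set, the differences $y=u^\beta-u^{\beta'}$ and $z=v^\beta-v^{\beta'}$ solve \eqref{lin} with $y_T=0$ and
\[
g=H_t(\cdot,Du^{\beta'})-H_t(\cdot,Du^\beta)+z\cdot\beta'+v^\beta\cdot(\beta-\beta').
\]
We apply Lemma \ref{lem.energy} with a constant $\lambda$ and $\psi=2\|y\|\,\|v^\beta\|\,\|\beta-\beta'\|_\sK$. With the Cauchy--Schwarz inequality, this gives
\[
\|y_t\|^2\le C[y]_\gamma[\beta-\beta']_\gamma\,\E_t\int_t^Te^{2\gamma(T-\tau)}\|v^\beta_\tau\|\,d\tau
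\le\frac{C}{\sqrt\gamma}\,e^{2\gamma(T-t)}[y]_\gamma[\beta-\beta']_\gamma .
\]
Thus $[b(u^\beta)-b(u^{\beta'})]_\gamma\le C[y]_\gamma\le C\gamma^{-1/2}[\beta-\beta']_\gamma$, and the map is a contraction for $\gamma$ large. This proves existence, uniqueness and \eqref{bounds}.

Finally, \eqref{stab} is Lemma \ref{lem.Lp} for $(y,z)=(u-u',v-v')$, with $V=\|v\|$, $f=|H-H'|_*$ and
\[
g_1=H'(\cdot,Du')-H(\cdot,Du),\qquad g_2=z\cdot b'(u')+v\cdot(b(u)-b'(u')).\qedhere
\]
\end{proof}

\section{The proof of Theorem \ref{thm.unique}}\label{sec.unique}

\subsection{Existence and uniqueness}
Consider the uncontrolled equation
\begin{equation}\label{free}
dY_t=\sqrt2\,dB_t+\sigma(Y_t)\,dW_t .
\end{equation}
By \eqref{cov} it has a unique strong solution. Two solutions driven by the same noises and started from $y$ and $y'$ satisfy
\begin{equation}\label{flow}
\big\|\sup_t|Y_t-Y'_t|\big\|_{L^p}\le C_p|y-y'| .
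\end{equation}
When $Y_{t_0}$ has law $m_0$, we denote by $\sm_t[W]$ the conditional law of $Y_t$ given $W$. It is a fixed adapted functional of $W$, and it is linear in $m_0$.

\begin{proof}[Proof of Theorem \ref{thm.unique}, first part]
Take any environment. Let $(u,v,M)$ solve \eqref{hj} with the data $H_t=H(\cdot,\cdot,m_t)$ and $\xi=G(\cdot,m_T)$. By Lemma \ref{lem.iw}, every control satisfies
\[
J(a)=\E u_{t_0}(X_{t_0})+\E\int_{t_0}^T\big(L(X_t,a_t,m_t)+a_t\cdot Du_t(X_t)+H(X_t,Du_t(X_t),m_t)\big)dt .
\]
The integrand is nonnegative. It vanishes only for $a_t=\beta_t(X_t)$, where $\beta_t=b_t(u_t)$. This feedback is bounded in $\sK$, hence bounded and Lipschitz in space. It is therefore the unique optimal control, and $u_{t_0}$ is the optimal cost.

Set $\tilde W=W+\int_{t_0}^\cdot\beta_t\,dt$. This is a Brownian motion under the probability $\tilde\bP^0$ with density $\mathcal E(-\int\beta\cdot dW)_T$. Since $\sum_k\beta^k\sigma_k=\beta$, the optimal state solves \eqref{free} with $\tilde W$ in place of $W$. The change of probability involves only $\Omega^0$, so the conditional law of $X_t$ given $\Omega^0$ is $\sm_t[\tilde W]$. Moreover, $(u,v,M)$ solves \eqref{dec} driven by $\tilde W$.

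Suppose that the environment is an equilibrium. Then $m=\sm[\tilde W]$, and the data of \eqref{dec} are fixed adapted functionals of $\tilde W$. Proposition \ref{prop.dec} provides a solution in the filtration generated by $\tilde W$. It is also a solution in the filtration $\mathbb F^0$, with $M=0$, and so it coincides with $u$ by uniqueness. Consequently $u$, $\beta$, $m$, $W=\tilde W-\int\beta\,dt$ and $d\bP^0/d\tilde\bP^0=\mathcal E(\int\beta\cdot d\tilde W)_T$ are all fixed functionals of the Brownian motion $\tilde W$. Similarly, $X$ is a fixed functional of $(\tilde W,B,X_{t_0})$. This determines the law of $(W,m,X)$. It also shows that $u_{t_0}$ is deterministic, and we set $U(t_0,\cdot,m_0)=u_{t_0}$.

For existence, start from the canonical space of a Brownian motion $\tilde W$ and put $m=\sm[\tilde W]$. Solve \eqref{dec} with the corresponding data, and define $\beta$, $W$ and $\bP^0$ by the formulas above. Then $u$ solves \eqref{hj} under $\bP^0$. By the first two paragraphs, the optimal state has conditional law $m$, so we have an equilibrium.
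\end{proof}

From now on we assume \eqref{hyp.lip}. We have seen that $U(t_0,\cdot,m_0)$ is the initial value of the solution of \eqref{dec} with data $\mathsf D(\sm_t[W])$. Let $\sm$ and $\sm'$ start from $m_0$ and $m_0'$. Integrating \eqref{flow} against an optimal coupling gives $\|\dd(\sm_t,\sm'_t)\|_{L^p}\le C_p\dd(m_0,m_0')$. Hence \eqref{stab} yields
\begin{equation}\label{Ulip}
\|U(t_0,\cdot,m_0)-U(t_0,\cdot,m_0')\|\le C\dd(m_0,m_0').
\end{equation}

\subsection{A finite-dimensional approximation}
For $n\ge1$, let $H^n(x,p,\by)$ and $G^n(x,\by)$ be obtained from $H(x,p,m^n_\by)$ and $G(x,m^n_\by)$ by mollifying in each variable $y^j$ at scale $1/n$. These functions are symmetric in $\by$ and satisfy the bounds in \eqref{hyp.H}. In each space $\mathcal X_R$, they are within $C/n$ of $\mathsf D(m^n_\by)$ and are $C/n$-Lipschitz in each $y^j$. We consider, for $w=w(t,x,\by)$,
\begin{equation}\label{wn}
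\begin{aligned}
-\partial_tw-\cL^{n+1}w&+H^n(x,D_xw,\by)\\
&+\sum_{j=1}^nD_pH^n\big(y^j,D_xw(t,y^j,\by),\by\big)\cdot D_{y^j}w=0,\qquad w(T)=G^n,
\end{aligned}
\end{equation}
where $\cL^{n+1}$ acts on $(x,\by)$. In contrast with \eqref{nash}, all the particles $y^j$ follow one and the same vector field, and this field does not depend on $x$.

\begin{prop}\label{prop.wn}
Equation \eqref{wn} has a classical solution $w^n$ on $[0,T]$, which is symmetric in $\by$. For all $(t,\by)$ and $j$,
\begin{gather}
\|w^n(t,\cdot,\by)\|\le C,\qquad\|D_{y^j}w^n(t,\cdot,\by)\|\le C/n,\label{wlip}\\
\|w^n(t,\cdot,\by)-U(t,\cdot,m^n_\by)\|\le Cr_n .\label{wU}
\end{gather}
Under \eqref{hyp.smooth}, the bound in \eqref{wU} improves to $C/n$.
\end{prop}

\begin{proof}
\emph{Step 1: existence and \eqref{wlip}.} The operator $\cL^{n+1}$ is uniformly elliptic, with coefficients in $C^{s+1}$. The nonlinearity in \eqref{wn} is locally Lipschitz from $C^1$ to $C^0$, and it loses one derivative in H\"older spaces. By the standard theory of semilinear parabolic equations, there is a unique solution on a maximal interval $(t_*,T]$. It is of class $C^{s+2}$ in space, and it can be continued as long as its $C^1$ norm stays bounded. It is symmetric by uniqueness.

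Let $t_0>t_*$. Let $Y^1,\dots,Y^n$ solve \eqref{free} from $(t_0,\by)$, with independent $B^j$ and the same $W$. Set
\[
u^n_t=w(t,\cdot,\bY_t),\quad v^{n,k}_t=\sum_j\sigma_k(Y^j_t)\cdot D_{y^j}w,\quad dM^n_t=\sqrt2\sum_jD_{y^j}w\cdot dB^j_t .
\]
By \eqref{cov}, for every $\beta\in\sK$,
\[
\cS v^n=\sum_jq(x-Y^j)\tr D^2_{xy^j}w,\qquad v^n\cdot\beta=\sum_j\beta(Y^j)\cdot D_{y^j}w .
\]
It\^o's formula then shows that $(u^n,v^n,M^n)$ is a bounded solution of \eqref{dec} on $[t_0,T]$, with the admissible data $H^n(\cdot,\cdot,\bY_t)$ and $G^n(\cdot,\bY_T)$. The first bound in \eqref{wlip} follows from \eqref{bounds}. Changing $y^j$ changes only $Y^j$, so the second follows from \eqref{stab} and \eqref{flow}. These bounds control the $C^1$ norm, and the solution is global.

\emph{Step 2: proof of \eqref{wU}.} We denote by a bar the conditional expectation given $W$. Given $W$, the $Y^j_t$ are independent, and the average of their laws is the flow $\sm_t$ started from $m^n_\by$. Let $(u,v)$ solve \eqref{dec} with the data $H_t=H(\cdot,\cdot,\sm_t)$ and $G(\cdot,\sm_T)$. Set
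\[
y=u^n-u,\qquad z=v^n-v,\qquad\delta H_t=H^n(\cdot,\cdot,\bY_t)-H_t .
\]
By \eqref{hyp.lip} and Lemma \ref{lem.emp}, $\ov{|\delta H_t|_*^p}\le C_pr_n^p$, and the same bound holds for $\ov{\|y_T\|^p}$. Since $y_{t_0}=w^n(t_0,\cdot,\by)-U(t_0,\cdot,m^n_\by)$, \eqref{stab} gives \eqref{wU}.

\emph{Step 3: the smooth case.} Assume \eqref{hyp.smooth}. The linear term in that expansion has conditional mean zero. Hence Lemma \ref{lem.emp} gives
\[
\ov{|\delta H_t|_*^p}+\ov{\|y_T\|^p}\le C_pn^{-p/2},\qquad\big|\ov{\delta H_t}\big|_*+\|\ov{y_T}\|\le C/n .
\]
Put $e_t=1/n+\ov{\|y_t\|^2}$. By \eqref{stab} and Jensen's inequality, for every $p$,
\begin{equation}\label{emom}
\Big\|\sup_te_t+\int_{t_0}^T\ov{\|z_t\|^2}\,dt\Big\|_{L^p}\le C_p/n .
\end{equation}
The nonlinearity $\Phi(u,v,H)=-H(\cdot,Du)-v\cdot D_pH(\cdot,Du)$ of \eqref{dec} is linear in $H$ and affine in $v$. By Taylor's formula, $(y,z)$ solves \eqref{lin} with
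\[
g=-D_pH_t\cdot Dy+z\cdot b_t(u)-v\cdot(D^2_{pp}H_t\,Dy)+\Phi(u,v,\delta H)+\mathcal R,
\]
where the derivatives of $H_t$ are evaluated at $Du$, and
\[
\|\mathcal R\|_s\le C(1+\|v\|)\big(\|y\|^2+|\delta H|_*^2\big)+C\|z\|\big(\|y\|+|\delta H|_*\big).
\]
The processes $u$, $v$ and $H_t$ depend only on $W$, and $\ov{M^n}=0$. Averaging the equation, we find that $(\ov y,\ov z)$ solves \eqref{lin} with
\[
\ov g=-D_pH_t\cdot D\ov y+\ov z\cdot b_t(u)-v\cdot(D^2_{pp}H_t\,D\ov y)+\Phi(u,v,\ov{\delta H})+\ov{\mathcal R}.
\]
The last two terms are bounded in $H^s$ by a multiple of
\[
f=(1+\|v\|)\,e+\big(e\,\ov{\|z\|^2}\big)^{1/2}.
\]
By \eqref{bounds} and Lemma \ref{lem.mart}(i), all moments of $\int\|v\|^2$ are bounded. With \eqref{emom} this gives $\|\int f^2dt\|_{L^4}\le C/n^2$. Lemma \ref{lem.Lp}, with $V=\|v\|$, now yields $\|\ov{y_{t_0}}\|\le C/n$. This is the claim, since $y_{t_0}$ is deterministic.
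\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.unique}, second part]
The Lipschitz bound is \eqref{Ulip}. Together with \eqref{wU} and the continuity of $w^n$, it shows that $U$ is continuous.

Given $(t_0,m_0)$, choose points $\by^n$ with $m^n_{\by^n}\to m_0$. In the notation of the previous proof, $m^n_{\bY_t}\to\sm_t$ in probability, where $\sm$ now starts from $m_0$. By \eqref{stab}, $u^n_t=w^n(t,\cdot,\bY_t)$ converges to the solution $u_t$ of \eqref{dec} with data $\mathsf D(\sm)$. Thus $u_t=U(t,\cdot,\sm_t)$, by \eqref{wU} and \eqref{Ulip}.

In any equilibrium, the optimal state therefore solves the conditional McKean--Vlasov equation with drift $\ba(t,X_t,m_t)$. The coefficients of this equation are Lipschitz in $(x,m)$. It has a pathwise unique solution, which is strong, and so $m$ is adapted to $W$.
\end{proof}

\section{The proof of Theorem \ref{thm.nash}}\label{sec.nash}

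We define
\[
u^i(t,\bx)=w^{N-1}(t,x^i,\bx^{-i}),\qquad\hat\alpha^i(t,\bx)=-D_pH(x^i,D_{x^i}u^i,m^{N,i}_\bx).
\]
By \eqref{wlip}, $\hat\alpha^i$ is bounded and $|D_{x^j}u^i|\le C/N$ for $j\ne i$.

Up to a permutation, $\bx^{-i}$ and $\bx^{-j}$ differ in one coordinate. Hence, by symmetry and \eqref{wlip},
\[
\big|\hat\alpha^j(t,\bx)+D_pH^{N-1}\big(x^j,D_xw^{N-1}(t,x^j,\bx^{-i}),\bx^{-i}\big)\big|\le C/N .
\]
It follows from \eqref{wn} that $(u^i)$ solves \eqref{nash}, and its terminal condition, up to errors bounded by $C/N$.

\begin{prop}\label{prop.nash}
Let $\alpha$ be a Nash equilibrium and set $\theta^i_t=\alpha^i_t-\hat\alpha^i(t,\bX_t)$. Then, for all $i$ and $t$,
\[
\E^\alpha_t\int_t^T|\theta^i_\tau|^2d\tau\le\frac C{N^2},\qquad|J^i(\alpha)-u^i(t_0,\bx)|\le\frac CN .
\]
\end{prop}

\begin{proof}
\emph{Step 1: verification.} For a strategy $\beta^i$, let $J^i_t(\beta^i)$ be the conditional cost of player $i$ on $[t,T]$ for the profile $(\beta^i,\alpha^{-i})$. It\^o's formula gives
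\begin{equation}\label{verif}
J^i_t(\beta^i)=u^i(t,\bX_t)+\E_t^{(\beta^i,\alpha^{-i})}\Big[\int_t^T\mathcal B^i_\tau(\beta^i_\tau)\,d\tau+\Xi^i_t\Big].
\end{equation}
Here
\[
\mathcal B^i(a)=L(X^i,a,m^{N,i}_\bX)+a\cdot D_{x^i}u^i+H(X^i,D_{x^i}u^i,m^{N,i}_\bX)
\]
lies between $c|a-\hat\alpha^i|^2$ and $C|a-\hat\alpha^i|^2$. The random variable $\Xi^i_t$ is the sum of $\int_t^T\sum_{j\ne i}D_{x^j}u^i\cdot\theta^j\,d\tau$ and of the errors mentioned above. It does not depend on $\beta^i$, and
\begin{equation}\label{Xi}
|\Xi^i_t|\le\frac CN+\frac CN\sum_j\int_t^T|\theta^j_\tau|\,d\tau .
\end{equation}

Player $i$ may switch to $\beta^i$ at time $t$ on any event known at that time. The Nash property therefore implies that $J^i_t(\alpha^i)\le J^i_t(\beta^i)$ almost surely. Define the nonincreasing function
\[
\Theta(t)=\max_i\sup_{t'\ge t}\Big\|\E^\alpha_{t'}\int_{t'}^T|\theta^i_\tau|^2d\tau\Big\|_{L^\infty}^{1/2},
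\]
with $\Theta(t)=0$ for $t\ge T$. Taking $\beta^i=0$ and using $L\ge c|a|^2-C$, we find $\Theta(t_0)\le C$. Taking $\beta^i=\hat\alpha^i$ in \eqref{verif}, we find
\begin{equation}\label{dev}
c\,\E^\alpha_t\int_t^T|\theta^i_\tau|^2d\tau\le\E^\alpha_t\big[(\Lambda_T-1)\,\Xi^i_t\big],\qquad
\Lambda=\mathcal E\Big(-\frac1{\sqrt2}\int_t^\cdot\theta^i\cdot dB^{i,\alpha}\Big).
\end{equation}

\emph{Step 2: the right-hand side of \eqref{dev} is quadratic.} Since $\Theta(t_0)\le C$, Lemma \ref{lem.mart}(iii) and Doob's inequality give $p_1>1$, independent of $N$, such that $\E^\alpha_t\sup\Lambda^{p_1}\le C$. Fix $p\in(1,p_1)$, with conjugate exponent $p'$. We have $\Lambda_T-1=-\int_t^T\Lambda\,\theta^i\cdot dB^{i,\alpha}/\sqrt2$. The Burkholder--Davis--Gundy and H\"older inequalities and Lemma \ref{lem.mart}(i) yield
\[
\big(\E^\alpha_t|\Lambda_T-1|^p\big)^{1/p}\le C\Theta(t).
\]
Next, let $h>0$ and $t'\ge t$. Splitting the integral at $t'+h$, we get
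\[
\E^\alpha_{t'}\int_{t'}^T\frac1N\sum_j|\theta^j_\tau|\,d\tau\le\sqrt h\,\Theta(t)+\sqrt T\,\Theta(t+h).
\]
By \eqref{Xi} and Lemma \ref{lem.mart}(i),
\[
\big(\E^\alpha_t|\Xi^i_t|^{p'}\big)^{1/p'}\le C\big(\sqrt h\,\Theta(t)+\Theta(t+h)+1/N\big).
\]

\emph{Step 3: conclusion.} We insert these two bounds in \eqref{dev}, at all times $t'\ge t$. Since $\Theta$ is nonincreasing,
\[
\Theta(t)^2\le C\,\Theta(t)\big(\sqrt h\,\Theta(t)+\Theta(t+h)+1/N\big).
\]
Choose $h$, independent of $N$, with $C\sqrt h\le1/2$. Then $\Theta(t)\le C(\Theta(t+h)+1/N)$. After at most $T/h+1$ iterations we obtain $\Theta(t_0)\le C/N$. The estimate on $J^i(\alpha)$ follows from \eqref{verif} with $\beta^i=\alpha^i$ and from \eqref{Xi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nash}]
The estimates on the values follow from Propositions \ref{prop.nash} and \ref{prop.wn}.

For the trajectories, \eqref{wU} and \eqref{Ulip} give $|\hat\alpha^i(t,\bx)-\ba(t,x^i,m^N_\bx)|\le Cr_N$. Since $\ba$ is Lipschitz in $(x,m)$,
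\[
|\alpha^i_t-\ba(t,\tilde X^i_t,m_t)|\le|\theta^i_t|+C\Big(r_N+|X^i_t-\tilde X^i_t|+\frac1N\sum_j|X^j_t-\tilde X^j_t|+\dd(m^N_{\tilde\bX_t},m_t)\Big).
\]
Given $W$, the $\tilde X^j_t$ are independent and the average of their laws is $m_t$. By Lemma \ref{lem.emp}, the last term is $O(r_N)$ in $L^2$. We conclude with Proposition \ref{prop.nash}, the last bound in \eqref{cov}, Doob's inequality and Gronwall's lemma, applied to $\max_i\E^\alpha\sup_{\tau\le t}|X^i_\tau-\tilde X^i_\tau|^2$.
\end{proof}

\section{The proof of Theorem \ref{thm.control}}\label{sec.control}

The value function $\cV^N$ is the classical solution of
\begin{equation}\label{hjbN}
-\partial_t\cV^N-\cL^N\cV^N+\frac1N\sum_iH_0(x^i,p^i)=\cF(m^N_\bx),\qquad\cV^N(T,\bx)=\cG(m^N_\bx),
\end{equation}
where $p^i=ND_{x^i}\cV^N$. The optimal feedback is $\alpha^{*,i}=-D_pH_0(x^i,p^i)$. We compare $p^i$ with
\[
\hat p^i(t,\bx)=D_xw^N(t,x^i,\bx).
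\]

\begin{lem}\label{lem.grad}
For all $i$, we have $|p^i-\hat p^i|\le C/N$ on $[0,T]\times(\T^d)^N$.
\end{lem}

\begin{proof}
Let $\bX$ be the optimal trajectory from an arbitrary initial condition, and let $P^i_t=p^i(t,\bX_t)$. We differentiate \eqref{hjbN} and apply It\^o's formula; this is legitimate because $p^i$ is a strong solution of the differentiated equation. We obtain
\begin{equation}\label{adjN}
-dP^i=\Big(\sum_kD\sigma_k(X^i)^\top Z^{i,k}-D_xH(X^i,P^i,m^N_\bX)\Big)dt-d\mathcal N^i,
\end{equation}
with $P^i_T=D_xG(X^i_T,m^N_{\bX_T})$. Here $\mathcal N^i$ is a local martingale and $d[\mathcal N^i,W^k]=Z^{i,k}dt$. As for \eqref{adj}, this implies $|P^i|\le C$.

Now let $\hat P^i_t=\hat p^i(t,\bX_t)$. We differentiate \eqref{wn} in $x$ and set $(x,\by)=(x^i,\bx)$. For a smooth function $\phi(x,\by)$,
\[
\cL^N[\phi(x^i,\bx)]=\big(\cL^{N+1}\phi+2\tr D^2_{xy^i}\phi\big)(x^i,\bx).
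\]
For $\phi=D_xw^N$, the last term is $O(1/N)$ by \eqref{wlip}. The drift of $X^j$ differs from the one in \eqref{wn} by at most $C|P^j-\hat P^j|+C/N$. Moreover, $|D^2_{xx}w^N|\le C$ and $|D^2_{xy^j}w^N|\le C/N$. Consequently $\hat P^i$ satisfies \eqref{adjN}, with its own martingale, up to a terminal error $C/N$ and an error in the drift bounded by
\[
C\Big(|P^i-\hat P^i|+\frac1N\sum_j|P^j-\hat P^j|+\frac1N\Big).
\]
Let $\epsilon(t)=\max_i\sup_\bx|p^i-\hat p^i|(t,\bx)$. It\^o's formula for $|P^i-\hat P^i|^2$ gives
$\epsilon(t)^2\le C/N^2+C\int_t^T\epsilon(\tau)^2d\tau$, and we conclude by Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.control}]
We start with an observation. Let $Y^1,\dots,Y^N$ be independent, with laws $m^i$ whose average is $m$. Then
\begin{equation}\label{bias}
|\E\cF(m^N_\bY)-\cF(m)|+|\E\cG(m^N_\bY)-\cG(m)|\le C/N .
\end{equation}
Indeed,
\[
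\cF(m^N_\bY)-\cF(m)=\int_0^1\frac1N\sum_i\int\frac{\delta\cF}{\delta m}\big(m+\lambda(m^N_\bY-m),\cdot\big)\,d(\delta_{Y^i}-m^i)\,d\lambda .
\]
In the $i$-th term, replace $Y^i$ by a fixed point inside $m^N_\bY$. By \eqref{hyp.lip} this costs $C/N$, and the resulting term has mean zero. The same argument applies to $\cG$.

Take a control for $\cU(t_0,m^N_\bx)$. Let particle $i$ use it with the initial state $x^i$ and the noise $B^i$. Given $\Omega^0$, the particles are independent and the average of their laws is $m_t$. By \eqref{bias}, the two costs differ by at most $C/N$. Hence $\cV^N(t_0,\bx)\le\cU(t_0,m^N_\bx)+C/N$.

For the opposite inequality, let $\bX$ solve \eqref{dyn} with $\alpha^i_t=\beta_t(X^i_t)$, where
\[
\beta_t=-D_pH_0\big(\cdot,D_x\ov{w^N(t,\cdot,\bX_t)}\big)
\]
and the bar is the conditional expectation given $W$. This is a conditional McKean--Vlasov system with Lipschitz coefficients, so it is well posed. The field $\beta$ is adapted to $W$, and the particles are independent given $W$. The Efron--Stein inequality in $H^{s+1}$ and \eqref{wlip} give
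\[
\E\big\|w^N(t,\cdot,\bX_t)-\ov{w^N(t,\cdot,\bX_t)}\big\|^2\le C/N .
\]
With Lemma \ref{lem.grad}, we deduce that $\E|\alpha^i_t-\alpha^{*,i}(t,\bX_t)|^2\le C/N$.

By verification in \eqref{hjbN}, the cost of $\alpha$ exceeds $\cV^N(t_0,\bx)$ by at most
\[
\frac CN\sum_i\E\int_{t_0}^T|\alpha^i_t-\alpha^{*,i}(t,\bX_t)|^2dt\le\frac CN .
\]
On the other hand, the feedback $\beta$ is admissible for $\cU(t_0,m^N_\bx)$. By \eqref{bias}, its mean field cost is within $C/N$ of the cost of $\alpha$. Thus $\cU(t_0,m^N_\bx)\le\cV^N(t_0,\bx)+C/N$.
\end{proof}

\section{Appendix}

The first lemma gathers the energy inequality and Garsia's lemma \cite[Chapter VI]{DM}, and the reverse H\"older inequality \cite[Theorem 3.1]{Ka}.

\begin{lem}\label{lem.mart}
Let $A$ be a continuous adapted nondecreasing process with $A_0=0$.

\textup{(i)} If $\E_t[A_T-A_t]\le K$ for all $t$, then $\E_t(A_T-A_t)^k\le k!\,K^k$ for all integers $k\ge1$. In particular, $\E\exp(A_T/2K)\le2$.

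\textup{(ii)} If $\E_t[A_T-A_t]\le\E_t\zeta$ for all $t$, then $\|A_T\|_{L^p}\le p\|\zeta\|_{L^p}$ for all $p\ge1$.

\textup{(iii)} Let $Z$ be a continuous martingale with $\E_t([Z]_T-[Z]_t)\le K$ for all $t$. There are $p>1$ and $C$, depending only on $K$, such that $\E_t(\mathcal E(Z)_T/\mathcal E(Z)_t)^p\le C$ for all $t$.
\end{lem}

The second lemma is the It\^o--Wentzell formula.

\begin{lem}\label{lem.iw}
Let $du=-g\,dt+v\cdot dW+dM$, where $u$ is bounded in $H^s$, $\int_0^T(\|g\|_{s-1}^2+\|v\|_s^2)\,dt<\infty$, and $M$ is an $H^s$-valued local martingale orthogonal to $W$ and $B$. Let $dX=a\,dt+\sqrt2\,dB+\sigma(X)\,dW$. Then
\[
u_t(X_t)-\int_0^t\big(-g_\tau+\nu\Delta u_\tau+\cS v_\tau+a_\tau\cdot Du_\tau\big)(X_\tau)\,d\tau
\]
is a local martingale. Its covariation with $W^k$ has density $(v^k+\sigma_k\cdot Du)(X)$.
\end{lem}

\begin{proof}
For each Fourier mode, this is the product rule for $\hat u_t(l)e^{2\pi il\cdot X_t}$. We can sum over $l$ because $s>d/2+2$, so that $H^s\subset C^2$.
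\end{proof}

The last lemma is the usual estimate for empirical measures. The proof by smoothing is that of \cite{BL}.

\begin{lem}\label{lem.emp}
Let $Y^1,\dots,Y^n$ be independent points of $\T^d$, and let $m$ be the average of their laws. For $p\ge2$ and $\varrho>d/2$,
\[
\|\dd(m^n_\bY,m)\|_{L^p}\le C_pr_n,\qquad\big\|\,\|m^n_\bY-m\|_{H^{-\varrho}}\big\|_{L^p}\le C_pn^{-1/2}.
\]
\end{lem}

\begin{proof}
In a Hilbert space, the average of $n$ independent centered vectors of norm at most $K$ has $L^p$ norm at most $C_pKn^{-1/2}$. This gives the second bound. For the first, we use
\[
\dd(m^n_\bY,m)\le C\sqrt\tau+\|D\Delta^{-1}e^{\tau\Delta}(m^n_\bY-m)\|_{L^2(\T^d)} .
\]
The same inequality applies to the last term, with $K^2=C\sum_{l\ne0}|l|^{-2}e^{-\tau|l|^2}$. We choose $\tau=n^{-2/d}$ if $d\ge3$ and $\tau=1/n$ otherwise.
\end{proof}

\end{document}
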